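\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ii}{\mathbf{i}}

\title{Identity Testing for Sparse Noncommutative Circuits\\ with Smaller Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arvind, Mukhopadhyay and Raja proved that a nonzero noncommutative polynomial
with $t$ monomials does not vanish on matrices of dimension $\log t+1$. We show
that $\log t$ can be replaced by an arbitrarily small power of it when the
polynomial is also easy to compute. If it has an algebraic branching program of
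size $S$, then dimension $O(\sqrt{\log t\,\log S\,\log\log t})$ suffices, and
so does dimension $O(\log S\,\log\log t)^L(\log t)^{1/2^L}$ for every $L\ge1$.

For a circuit of size $s$ this gives a randomized black-box identity test with
matrices of dimension $s^{O(\log(2+\log\log t/\log s))}$. The dimension is
$s^{O(\log A)}$ for $t=2^{s^A}$, where the earlier bound is $s^A$. It is
$s^{O(\log\log s)}$ as long as $\log t$ is quasipolynomial in $s$, and it never
exceeds $s^{O(\log s)}$. The results hold in characteristic zero and in every
fixed positive characteristic.

The proof composes two automata on the same set of states, in place of their
product. This is made possible by a representation of the Weyl algebra in which
every element has a scalar leading term.
\end{abstract}

\section{Introduction}

The study of arithmetic computation in the free algebra
$\F\langle z_1,\ldots,z_n\rangle$ goes back to Hyafil \cite{Hya77} and Nisan
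\cite{N91}. In the black-box identity testing problem we may evaluate a
polynomial $f$ of this algebra on square matrices over $\F$ or an extension
field, and must decide whether $f=0$. Random matrices will do, provided their
dimension $k$ is so large that $f$ is not a polynomial identity for
$\MM_k(\F)$. The question is how large $k$ has to be.

We consider circuits with addition and multiplication gates of fan-in two,
where each multiplication has a left and a right input. We also use the
following model.

\begin{definition}
An \emph{algebraic branching program} (ABP) is a directed acyclic multigraph
with a source and a sink, whose edges are labeled by affine forms in
$z_1,\ldots,z_n$. It computes the sum, over all paths from the source to the
sink, of the ordered product of the labels on the path. Its \emph{size} is the
number of vertices.
\end{definition}

Bogdanov and Wee \cite{BW05} based a test on the Amitsur--Levitzki theorem
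\cite{AL}, with dimension about half the degree. A circuit of size $s$ can have
degree exponential in $s$, so this test is not efficient in general. Arvind,
Mukhopadhyay and Raja replaced the degree by the logarithm of the sparsity.
All logarithms here are to base two.

\begin{theorem}[\cite{AMR16}; see also \cite{AJMR19}]\label{thm-amr}
A nonzero polynomial with $t$ monomials is not a polynomial identity for
matrices of dimension $\lfloor\log t\rfloor+1$ over a sufficiently large field.
\end{theorem}

This gives a polynomial-time test when $\log t$ is polynomial in $s$. However,
$\log t$ can itself be exponential in $s$. Later work handles such polynomials
by restricting the circuit: $+$-regular circuits of depth three \cite{AJMR19},
and of depth $\Delta$ with dimension $s^{O(\Delta^2)}$ \cite{BR24}. The explicit
hitting sets for ABPs in \cite{FS13,BLM26} use dimension polynomial in the size
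of the program.

Theorem~\ref{thm-amr} makes no use of the computation of $f$. Its automaton has
one state for each position that it inspects, and it is not clear how to reuse
states. An automaton for short pieces of a word can be combined with an
automaton for the sequence of pieces, but the product construction multiplies
their sizes and saves nothing. In this paper we combine them at the cost of the
\emph{larger} of the two sizes, times a factor that is logarithmic in the size
of an ABP for $f$ and in the number of pieces.

\section{Main Result}

\begin{theorem}\label{thm-main}
Let $\F$ be a field with more than $d$ elements. Let $p$ be its characteristic
if this is positive, and let $p=2$ otherwise. Let
$f\in\F\langle z_1,\ldots,z_n\rangle$ be a nonzero polynomial of degree $d$,
with $t$ monomials, computed by an ABP of size $S$. Put
\[
R=1+\min(d,\lfloor\log t\rfloor),\qquad
M=1+\lceil\log R\rceil\,\lceil\log(R^4S^2)\rceil .
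\]
Then $f$ is not a polynomial identity for $\MM_k(\F)$ in either of the
following cases:
\begin{enumerate}
\item[(a)] $k\ge 2\sqrt{pMR}+1$;
\item[(b)] $k\ge (pM)^L\,\lceil R^{1/2^L}\rceil$ for some integer $L\ge0$.
\end{enumerate}
\end{theorem}

The case $L=0$ is Theorem~\ref{thm-amr}. Since $R\le d+1\le S$, we have
$M=O(\log S\,\log R)$ for $R\ge2$. So for fixed $p$, part (a) improves on
Theorem~\ref{thm-amr} as soon as $\log S=o(\log t/\log\log t)$. Part (b) gives
dimension $(\log t)^{o(1)}$ whenever $\log S=(\log t)^{o(1)}$.

Now let $f$ be computed by a circuit with $s\ge2$ gates. Unfolding the circuit
gives a formula with at most $2^s$ leaves. Series and parallel composition turn
the formula into an ABP of size $S\le2^s+1$, so $M=O(s^2)$. Take
$L=\lceil\log(2+\log R/\log s)\rceil$. Then $R^{1/2^L}\le s$, and part (b)
applies with $k=(pM)^Ls$. The entries of $f$ on generic $k\times k$ matrices
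have degree at most $2^s$. We substitute random elements of a set of size
$2^{s+1}$, taken from an extension field if necessary, and apply the
DeMillo--Lipton--Schwartz--Zippel lemma \cite{DL78,Sch80,Zip79}. As
$\log R\le\min(s+1,\,1+\log\log t)$ for $t\ge2$, we obtain the following.

\begin{corollary}\label{cor}
Fix the characteristic of $\F$. Given a black box for a circuit of size $s$
whose output has at most $t\ge2$ monomials, we can test whether the output is
zero, with one-sided error at most $1/2$, by one query on random matrices of
dimension
\[
s^{O\left(\log\left(2+\frac{\min(s,\ \log\log t)}{\log s}\right)\right)}.
\]
\end{corollary}

\begin{remark}
Theorem~\ref{thm-amr} says that an identity for $k\times k$ matrices has at
least $2^k$ monomials. By part (a), for fixed $p$, an identity with an ABP of
size $S$ has at least $2^{\Omega(k^2/(\log S\log k))}$ monomials. By part (b),
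if $\log S=k^{o(1)}$ then it has at least $2^{k^A}$ monomials for every constant
$A$ and all large $k$.
\end{remark}

\begin{remark}
The standard identity of degree $2k$ has $(2k)!$ monomials and an ABP of size
$4^k$. So the best bounds one could hope for are $O(\log t/\log\log t)$ and
$O(\log S)$. The second is a conjecture going back to \cite{BW05}, and would
give a polynomial-time test for all circuits. We prove neither. In particular,
Theorem~\ref{thm-main} gains nothing when $\log S$ is comparable to $\log t$,
or when the characteristic is positive and exceeds $\log t$.
\end{remark}

We now set up the proof. Say that a polynomial \emph{vanishes in dimension $k$}
if it is zero on $k\times k$ matrices whose entries are distinct commuting
indeterminates. It is then zero on $k\times k$ matrices over every commutative
algebra over its field of coefficients, and it vanishes in all smaller
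dimensions. When $|\F|>\deg f$, vanishing in dimension $k$ is equivalent to
being an identity for $\MM_k(\F)$.

\subsubsection*{A rank measure}

Write $f[w]$ for the coefficient of a word $w$ in $f$. Let $V(f)$ be the span
of the polynomials $\sum_w f[uwv]\,w$, where $u,v$ range over all words. Put
$\mu(f)=\dim V(f)$. This is the rank of the matrix with entry $f[uwv]$ in row
$(u,v)$ and column $w$, a two-sided version of Nisan's measure \cite{N91}.

An algebra $\A$ \emph{recognizes} a polynomial or formal series $f$ if
$f[w]=\lambda(\pi(w))$ for some homomorphism $\pi$ from the free algebra to
$\A$ and some linear form $\lambda$ on $\A$. The following facts are standard
(see \cite{Reu80}).

\begin{lemma}\label{lem-mu}
\begin{enumerate}
\item[(i)] If $h\in V(f)$ then $\mu(h)\le\mu(f)$.
\item[(ii)] $\mu(f)$ is the least dimension of an algebra recognizing $f$.
\item[(iii)] If $\A$ recognizes a series, then its part of degree $r$ in a
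given subset of the variables is recognized by an algebra of dimension
$(r+1)\dim\A$.
\item[(iv)] If $f$ has an ABP of size $S$ then $\mu(f)\le S^2$.
\item[(v)] Suppose the coefficients of $f$ lie in a subring of the field, and
$\bar f$ is the image of $f$ under a homomorphism from this subring to a field.
Then $\mu(\bar f)\le\mu(f)$. If $f$ vanishes in dimension $k$, so does $\bar f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), note that $V(h)\subseteq V(f)$.

For (ii), if $\A$ recognizes $f$, then each row of the matrix is a linear form
on $\A$ composed with $\pi$, so $\mu(f)\le\dim\A$. Conversely, extend $f[\cdot]$
linearly. The elements $a$ with $f[uav]=0$ for all $u,v$ form an ideal of
codimension $\mu(f)$, and the quotient recognizes $f$.

For (iii), use $\A[\epsilon]/(\epsilon^{r+1})$. Multiply the images of the given
variables by $\epsilon$ and apply $\lambda$ to the coefficient of $\epsilon^r$.

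For (iv), let $A_0+\sum_iA_iz_i$ be the adjacency matrix of the ABP and let
$G=(I-A_0)^{-1}$. Then $f[z_{i_1}\cdots z_{i_l}]$ is the source--sink entry of
$GA_{i_1}G\cdots A_{i_l}G$, so $\MM_S(\F)$ recognizes $f$.

For (v), a bound on $\mu$ is the vanishing of certain minors, and vanishing in
dimension $k$ is a system of integer linear equations in the coefficients. Both
are preserved by homomorphisms.
\end{proof}

\subsubsection*{Converting to a polynomial of small $y$-degree}

We will work with polynomials in one variable $x$ and finitely many variables
$y_i$. Such a polynomial \emph{has $y$-degree $r$} if each of its monomials
contains exactly $r$ occurrences of the $y_i$. The number of occurrences of $x$
is unrestricted. The halving argument in the next lemma and the automaton in
the one after it are those of \cite{AMR16}.

\begin{lemma}\label{lem-convert}
In the setting of Theorem~\ref{thm-main}, there is a nonzero polynomial $g$
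over a field of characteristic $p$, of $y$-degree less than $R$ and with
$\mu(g)\le RS^2$, which vanishes in every dimension in which $f$ does.
\end{lemma}

\begin{proof}
Start with the monomials of $f$ of degree $d$. While at least two remain, pick
a position where they do not all agree. Keep those that have the least frequent
of the letters occurring there. Each step at least halves the set and uses a
new position. So we obtain a set $J$ of $r<R$ positions and a monomial $w$ that
no other monomial of degree $d$ matches on $J$.

Let $g$ be the part of $y$-degree $r$ of $f(x+y_1,\ldots,x+y_n)$. Consider the
word of length $d$ that has $y_i$ at each position of $J$ where $w$ has $z_i$,
and $x$ elsewhere. Its coefficient in $g$ is $f[w]\ne0$. If $f$ vanishes in
dimension $k$, then so does $g$. If $(\A,\pi,\lambda)$ recognizes $f$, then
$x\mapsto\sum_i\pi(z_i)$, $y_i\mapsto\pi(z_i)$ recognizes
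$f(x+y_1,\ldots,x+y_n)$. Hence $\mu(g)\le RS^2$ by Lemma~\ref{lem-mu}.

In characteristic zero, Chevalley's extension theorem
\cite[Theorem 10.2]{Mat} gives a valuation ring of $\F$ whose maximal ideal
contains $2$. Divide $g$ by a coefficient of least valuation and pass to the
residue field. The result is nonzero, and Lemma~\ref{lem-mu}(v) applies.
\end{proof}

\begin{lemma}\label{lem-stair}
A nonzero polynomial of $y$-degree $r$ does not vanish in dimension $r+1$.
\end{lemma}

\begin{proof}
Index rows and columns by $0,\ldots,r$. Substitute
$\mathrm{diag}(\alpha_0,\ldots,\alpha_r)$ for $x$. For $y_i$ substitute the
matrix with entries $\beta_{j,i}$ in positions $(j-1,j)$ and zeros elsewhere.
The word $x^{l_0}y_{i_1}x^{l_1}\cdots y_{i_r}x^{l_r}$ contributes
$\prod_j\alpha_j^{l_j}\prod_j\beta_{j,i_j}$ to the entry $(0,r)$. Distinct words
give distinct monomials.
\end{proof}

\subsubsection*{Reusing variables}

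The next lemma is where the small rank is used. It merges the two halves of a
polynomial recursively, as in the generator of Forbes and Shpilka \cite{FS13}.
The cost of a merge is bounded by a set-pair argument in the style of
Bollob\'as \cite{Bol65}.

\begin{lemma}\label{lem-colors}
Let $Y_0,\ldots,Y_q$ be disjoint copies of a finite tuple of commuting
variables, and let $P(Y_0,\ldots,Y_q)$ be a nonzero polynomial over a field.
Suppose that for each $1\le j\le q$ it is a sum of at most $N$ products of a
polynomial in $Y_0,\ldots,Y_{j-1}$ and a polynomial in $Y_j,\ldots,Y_q$. Let
\[
m=1+\lceil\log(q+1)\rceil\,\lfloor\log N\rfloor,
\]
and let $a_1,\ldots,a_m$ be further disjoint copies of the tuple. Then
$P(a_{\chi(0)},\ldots,a_{\chi(q)})\ne0$ for some map
$\chi:\{0,\ldots,q\}\to[m]$.
\end{lemma}

\begin{proof}
We use induction on $q$, for all fields at once. The case $q=0$ is clear.
Otherwise split the tuples into a left and a right half, each with at most
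$\lceil(q+1)/2\rceil$ members, and put $m'=m-\lfloor\log N\rfloor$.

Apply the induction hypothesis to the left half, adjoining the variables of the
right half to the field. This replaces the left tuples by tuples from a list
$b_1,\ldots,b_{m'}$ and keeps the polynomial nonzero. Next adjoin the $b_i$ to
the original field and do the same for the right half, with a new list
$b'_1,\ldots,b'_{m'}$. The result is a nonzero sum of at most $N$ products of a
polynomial in the $b_i$ and a polynomial in the $b'_j$.

Now identify disjoint pairs $b_i=b'_j$, one at a time, for as long as this can
be done without making the polynomial zero. Suppose $l$ unpaired tuples remain
on each side, so that $m'+l$ tuples are in use. Adjoin the paired tuples to the
field. We are left with a nonzero polynomial $Q$ in $l$ left and $l$ right
arguments. It is a sum of at most $N$ products across the two sides, and it
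vanishes whenever a left argument equals a right argument.

Take new tuples $w_1,\ldots,w_{2l}$. For $l$-element sets $J,J'\subseteq[2l]$,
evaluate $Q$ with left arguments $(w_i)_{i\in J}$ and right arguments
$(w_i)_{i\notin J'}$. These values form a matrix of rank at most $N$. The entry
for $J=J'$ is $Q$ with its variables renamed, so it is nonzero. For $J\ne J'$
the two sides share an argument, so the entry is zero. Thus
$2^l\le\binom{2l}{l}\le N$, and $m'+l\le m$.
\end{proof}

\subsubsection*{Matrices with scalar leading terms}

Let $E$ be a field of characteristic $p$ and let $e=p^b$. We use the usual
$e$-dimensional representation of the Weyl algebra in characteristic $p$ (see
\cite{Rev73}). On the space
\[
E[s_1,\ldots,s_b]/(s_1^p,\ldots,s_b^p),
\]
let $H_j$ be multiplication by $s_j$ and let $D_j=\partial/\partial s_j$. Then
$D_jH_j-H_jD_j=I$, and all other pairs of these operators commute.

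The $e^2$ operators $H^\alpha D^\beta$ with $\alpha,\beta\in\{0,\ldots,p-1\}^b$
form a basis of $\MM_e(E)$. By taking tensor products, it is enough to check
this for $b=1$. Suppose $\sum_{\beta<p}c_\beta(H)D^\beta=0$ with
$\deg c_\beta<p$. Applying this relation to $s_1^\beta$, for the least $\beta$
with $c_\beta\ne0$, gives $\beta!\,c_\beta=0$, a contradiction.

Take commuting indeterminates $\delta$ and $\xi_{z,\alpha,\beta}$, where $z$
ranges over $x$ and the $y_i$, and $\alpha,\beta$ are as above. Let $\D$ be the
algebra over $E[\delta,\xi]$ generated by $\theta_1,\ldots,\theta_b$ and
$\omega_1,\ldots,\omega_b$, subject to
\[
\omega_j\theta_j-\theta_j\omega_j=\delta^2,
\]
with all other pairs commuting. It is a free $E[\delta]$-module on the ordered
monomials in $Y=(\xi,\theta,\omega)$. The quotient $\D/\delta\D$ is the
\emph{commutative} polynomial ring $E[Y]$. We write $\bar U$ for the image of
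$U\in\D$ in it. Define a homomorphism $\sigma$ from the free algebra to $\D$ by
\[
\sigma(z)=\sum_{\alpha,\beta}\xi_{z,\alpha,\beta}\,\theta^\alpha\omega^\beta .
\]

Let $a=(a_\xi,a_\theta,a_\omega)$ be a value of $Y$ in an extension field $E'$
of $E$. The assignments
\[
\xi\mapsto a_\xi I,\qquad
\theta_j\mapsto a_{\theta_j}I+\delta H_j,\qquad
\omega_j\mapsto a_{\omega_j}I+\delta D_j
\]
respect the relations. So they define an $E[\delta]$-algebra homomorphism
$\rho_a:\D\to\MM_e(E'[\delta])$, and
\begin{equation}\label{eq-scalar}
\rho_a(U)\equiv\bar U(a)\,I\pmod\delta\qquad\text{for all }U\in\D .
\end{equation}
On the other hand, set $\delta=1$ and $a_\theta=a_\omega=0$, and leave $\xi$
indeterminate. Then the $\sigma(z)$ become the matrices
$\sum\xi_{z,\alpha,\beta}H^\alpha D^\beta$. These are generic $e\times e$
matrices, up to an invertible linear change of the variables
$\xi_{z,\cdot,\cdot}$ for each $z$.

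Thus $\sigma$ detects every polynomial that $e\times e$ matrices detect. Yet by
\eqref{eq-scalar} its values act as scalars to leading order, which leaves all
$e$ states available to a second automaton.

\subsubsection*{Composing two automata}

\begin{proposition}\label{prop}
Let $g$ be a nonzero polynomial of $y$-degree $r$ over a field $E$ of
characteristic $p$, with $\mu(g)\le N$. Let $e$ be a power of $p$ and let
$\ell\ge1$ be an integer. Suppose that no nonzero element of $V(g)$ having a
$y$-degree less than $\ell$ vanishes in dimension $e$. Put
\[
q=\lfloor r/\ell\rfloor,\qquad m=1+\lceil\log(q+1)\rceil\,\lfloor\log N\rfloor.
\]
Then:
\begin{enumerate}
\item[(1)] $g$ does not vanish in dimension $q+1+me$.
\item[(2)] There is a nonzero homogeneous polynomial $h$ of degree $q$ over an
extension field of $E$, with $\mu(h)\le(q+1)N$, such that if $g$ vanishes in
dimension $me$ then $h$ vanishes in dimension $e$.
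\end{enumerate}
\end{proposition}

\begin{proof}
For a sequence $\ii=(i_1,\ldots,i_q)$ of indices, define
\[
T_\ii=\sum_{u_0,\ldots,u_q}g[u_0y_{i_1}u_1\cdots y_{i_q}u_q]\;
\sigma(u_0)\otimes\cdots\otimes\sigma(u_q)\ \in\ \D^{\otimes(q+1)}.
\]
The sum is over all words $u_j$, and has finitely many nonzero terms. The
tensor product is over $E[\delta]$.

\begin{claim}\label{cl-nonzero}
Some $T_\ii$ is nonzero.
\end{claim}

Every monomial of $g$ has a unique factorization
$u_0y_{i_1}u_1\cdots y_{i_q}u_q$ in which $u_0,\ldots,u_{q-1}$ have $y$-degree
$\ell-1$. The word $u_q$ then has $y-$degree $r-q\ell<\ell$. So for some $\ii$
the tensor
\[
\tau=\sum g[u_0y_{i_1}u_1\cdots y_{i_q}u_q]\;u_0\otimes\cdots\otimes u_q,
\]
summed over words of these $y$-degrees only, is nonzero.

Let $V_j$ be the subspace of $V(g)$ consisting of the elements of $y$-degree
$j$. Fixing the words in all factors of $\tau$ but one leaves an element of
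$V(g)$ of the prescribed $y$-degree. Hence
$\tau\in V_{\ell-1}^{\otimes q}\otimes V_{r-q\ell}$. By hypothesis, evaluation
on generic $e\times e$ matrices is injective on each of these factors. So
$\tau$ stays nonzero when its factors are evaluated on $q+1$ independent tuples
of generic matrices.

Now specialize $T_\ii$ by $\delta=1$, $\theta_j=H_j$ and $\omega_j=D_j$, with a
separate copy of $\xi$ in each factor. In each of the first $q$ factors, take
the part of degree $\ell-1$ in the variables $\xi_{y_i,\alpha,\beta}$. The result
is the nonzero tensor just obtained. This proves the claim.

\medskip
Let $\delta^\nu$ be the largest power of $\delta$ that divides all the $T_\ii$.
Reducing $\delta^{-\nu}T_\ii$ modulo $\delta$ gives commutative polynomials
$P_\ii(Y_0,\ldots,Y_q)$ over $E$, not all zero.

\begin{claim}\label{cl-rank}
Every nonzero $P_\ii$ satisfies the hypothesis of Lemma~\ref{lem-colors}.
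\end{claim}

The matrix $(g[uv])_{u,v}$ has rank at most $\mu(g)\le N$ and finitely many
nonzero entries. Cut the word $u_0y_{i_1}\cdots y_{i_q}u_q$ just before $u_j$.
It follows that $T_\ii$ is a sum of at most $N$ tensors, each a product across
the corresponding cut. So the coefficient matrix of $T_\ii$ across this cut, in
the basis of ordered monomials, has all its minors of order $N+1$ equal to
zero. These minors remain zero after we divide by $\delta^\nu$ and set
$\delta=0$. This proves the claim.

\medskip
By Lemma~\ref{lem-colors} we can fix $\ii^*$ and $\chi$ such that
\[
P_{\ii^*}(a_{\chi(0)},\ldots,a_{\chi(q)})\ne0
\quad\text{in } E'=E(a_1,\ldots,a_m).
\]
Let $k_1,\ldots,k_m$ be nonnegative multiples of $e$, with sum $k$. Let $\rho$
be the block diagonal representation of $\D$ whose $c$th block is the direct
sum of $k_c/e$ copies of $\rho_{a_c}$. Let $\Pi_c$ be the coordinate projection
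onto that block.

\begin{claim}\label{cl-eval}
Suppose $g$ vanishes in dimension $k$. Then for all $k\times k$ matrices $B_i$
over a polynomial ring over $E'$, in variables other than $\delta$,
\[
\Gamma:=\sum_{\ii}\ \sum_{c_0,\ldots,c_q\in[m]}P_\ii(a_{c_0},\ldots,a_{c_q})\;
\Pi_{c_0}B_{i_1}\Pi_{c_1}\cdots B_{i_q}\Pi_{c_q}=0 .
\]
\end{claim}

Substitute $x\mapsto\rho(\sigma(x))$ and
$y_i\mapsto\rho(\sigma(y_i))+\eta B_i$ in $g$, where $\eta$ is a new
indeterminate. The result is zero. Its coefficient of $\eta^q$ is
$\sum_\ii\Lambda_\ii(T_\ii)$, where $\Lambda_\ii$ is the $E[\delta]$-linear map
\[
\Lambda_\ii(U_0\otimes\cdots\otimes U_q)=
\rho(U_0)B_{i_1}\rho(U_1)\cdots B_{i_q}\rho(U_q).
\]
Multiplication by $\delta$ is injective on the target, so also
$\sum_\ii\Lambda_\ii(\delta^{-\nu}T_\ii)=0$. By \eqref{eq-scalar} we have
$\rho(U)\equiv\sum_c\bar U(a_c)\Pi_c\pmod\delta$. Setting $\delta=0$ therefore
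gives $\Gamma=0$, as claimed.

\medskip
To prove (1), take $k_c=e\lceil|\chi^{-1}(c)|/e\rceil$, so that $k\le q+1+me$.
There are then distinct coordinates $v_0,\ldots,v_q$ with $v_j$ in block
$\chi(j)$. Let $B_i$ have entry $1$ in position $(v_{j-1},v_j)$ whenever
$i^*_j=i$, and zeros elsewhere. The $\Pi_c$ are diagonal, so the only
contribution to the entry $(v_0,v_q)$ of $\Gamma$ comes from the path
$v_0,v_1,\ldots,v_q$. This entry is
$P_{\ii^*}(a_{\chi(0)},\ldots,a_{\chi(q)})\ne0$. By Claim~\ref{cl-eval}, $g$ does
not vanish in dimension $k$, nor in any larger dimension.

To prove (2), put $c_0=\chi(0)$. In new noncommuting variables $y_{i,c}$ define
\[
h=\sum_\ii\ \sum_{c_1,\ldots,c_q\in[m]}P_\ii(a_{c_0},a_{c_1},\ldots,a_{c_q})\;
y_{i_1,c_1}\cdots y_{i_q,c_q}.
\]
It is nonzero by the choice of $\ii^*$ and $\chi$. Take every $k_c$ equal to
$e$, and let $Z_{i,c}$ be generic $e\times e$ matrices. Let $B_i$ have the block
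$Z_{i,c'}$ in position $(c,c')$, for all $c$ and $c'$. The sum of the blocks in
block row $c_0$ of $\Gamma$ is $h(Z)$. So if $g$ vanishes in dimension $me$,
then $h$ vanishes in dimension $e$.

It remains to bound $\mu(h)$. Let $\psi_c(U)\in E'[\delta]$ be the top left
entry of $\rho_{a_c}(U)$. Define $\tilde h$ in the same way as $h$, but with
the coefficients $(\psi_{c_0}\otimes\cdots\otimes\psi_{c_q})(T_\ii)$. By
\eqref{eq-scalar}, $\delta^{-\nu}\tilde h$ has coefficients in $E'[\delta]$ and
becomes $h$ at $\delta=0$. Let $(\A,\pi,\lambda)$ recognize $g$, with
$\dim\A\le N$. Extend scalars to $E'(\delta)$ and put
\[
\Phi_c=\sum_{|u|\le\deg g}\psi_c(\sigma(u))\,\pi(u).
\]
Expanding the product shows that
\[
\tilde h[y_{i_1,c_1}\cdots y_{i_q,c_q}]=
\lambda\bigl(\Phi_{c_0}\,\pi(y_{i_1})\Phi_{c_1}\cdots\pi(y_{i_q})\Phi_{c_q}\bigr).
\]
Thus $\tilde h$ is the part of degree $q$ of a series recognized by $\A$
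through $y_{i,c}\mapsto\pi(y_i)\Phi_c$. Parts (ii), (iii) and (v) of
Lemma~\ref{lem-mu} give $\mu(h)\le\mu(\tilde h)\le(q+1)N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $g$ be given by Lemma~\ref{lem-convert}, and let $r<R$ be its $y$-degree.
It is enough to show that $g$ does not vanish in the stated dimensions.

\medskip\noindent\emph{Part (a).}
If $pR<M$ then $R\le\sqrt{pMR}$, and Lemma~\ref{lem-stair} suffices. Otherwise
let $e$ be the largest power of $p$ not exceeding $\sqrt{pR/M}$. Then
$e>\sqrt{R/(pM)}$. By Lemma~\ref{lem-stair}, the hypothesis of
Proposition~\ref{prop} holds with $\ell=e$ and $N=RS^2$, and we have $m\le M$.
So $g$ does not vanish in dimension
\[
\lfloor r/e\rfloor+1+me\ \le\ R/e+1+Me\ \le\ 2\sqrt{pMR}+1 .
\]

\medskip\noindent\emph{Part (b).}
For positive integers $Q$ and $N$, consider all nonzero polynomials over fields
of characteristic $p$ that have a $y$-degree less than $Q$ and satisfy
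$\mu\le N$. Let $\kappa(Q,N)$ be the least dimension in which none of them
vanishes. By Lemma~\ref{lem-stair}, $\kappa(Q,N)\le Q$.

\begin{claim}\label{cl-rec}
With $Q'=\lceil\sqrt Q\rceil$, we have
$\kappa(Q,N)\le p\,\bigl(1+\lceil\log Q\rceil\lfloor\log N\rfloor\bigr)\,
\kappa(Q',Q'N)$.
\end{claim}

Let $e$ be the least power of $p$ with $e\ge\kappa(Q',Q'N)$, so that
$e\le p\,\kappa(Q',Q'N)$. Take any polynomial $g_0$ in the class defining
$\kappa(Q,N)$. By Lemma~\ref{lem-mu}(i), it satisfies the hypothesis of
Proposition~\ref{prop} with $\ell=Q'$. Its $y$-degree is less than
$Q\le Q'^2$, so $q<Q'$. The polynomial $h$ from part (2) therefore has
$y$-degree less than $Q'$ and satisfies $\mu(h)\le Q'N$. Hence $h$ does not
vanish in dimension $e$, and $g_0$ does not vanish in dimension $me$. This
proves the claim.

\medskip
We now show by induction on $L$ that
\[
\kappa(Q,N)\le(pM)^L\lceil Q^{1/2^L}\rceil
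\qquad\text{whenever } Q\le R\text{ and }NQ^3\le R^4S^2 .
\]
If $L=0$ or $Q\le2$, this follows from $\kappa(Q,N)\le Q$. Let $L\ge1$ and
$Q\ge3$. Then $Q'^4\le Q^3$: for $Q=3,4$ we have $Q'=2$, and for $Q\ge5$ we have
$\sqrt Q+1\le Q^{3/4}$. So the pair $(Q',Q'N)$ again satisfies both conditions.
Claim~\ref{cl-rec} and the induction hypothesis give
\[
\kappa(Q,N)\le pM\cdot(pM)^{L-1}\lceil Q'^{\,1/2^{L-1}}\rceil
=(pM)^L\lceil Q^{1/2^L}\rceil .
\]
The equality holds because an integer is at least $Q'$ exactly when it is at
least $\sqrt Q$. Taking $Q=R$ and $N=RS^2$ proves part (b).
\end{proof}

\begin{thebibliography}{AJMR19}

\bibitem[AL50]{AL} S.~A. Amitsur and J.~Levitzki. Minimal identities for
algebras. \emph{Proc. Amer. Math. Soc.} 1 (1950), 449--463.

\bibitem[AJMR19]{AJMR19} V.~Arvind, P.~S. Joglekar, P.~Mukhopadhyay and
S.~Raja. Randomized polynomial-time identity testing for noncommutative
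circuits. \emph{Theory of Computing} 15 (2019).

\bibitem[AMR16]{AMR16} V.~Arvind, P.~Mukhopadhyay and S.~Raja. Randomized
polynomial time identity testing for noncommutative circuits. arXiv:1606.00596,
2016.

\bibitem[BR24]{BR24} G.~V.~S. Bharadwaj and S.~Raja. Randomized black-box PIT
for small depth $+$-regular non-commutative circuits. arXiv:2411.06569, 2024.

\bibitem[BLM+26]{BLM26} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay,
R.~Saptharishi, P.~Shastri and A.~K. Sinhababu. Hitting sets from derivations:
Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

\bibitem[BW05]{BW05} A.~Bogdanov and H.~Wee. More on noncommutative polynomial
identity testing. \emph{Proc. CCC}, 2005.

\bibitem[Bol65]{Bol65} B.~Bollob\'as. On generalized graphs. \emph{Acta Math.
Acad. Sci. Hungar.} 16 (1965), 447--452.

\bibitem[DL78]{DL78} R.~A. DeMillo and R.~J. Lipton. A probabilistic remark on
algebraic program testing. \emph{Inform. Process. Lett.} 7 (1978), 193--195.

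\bibitem[FS13]{FS13} M.~A. Forbes and A.~Shpilka. Quasipolynomial-time identity
testing of non-commutative and read-once oblivious algebraic branching
programs. \emph{Proc. FOCS}, 2013.

\bibitem[Hya77]{Hya77} L.~Hyafil. The power of commutativity. \emph{Proc.
FOCS}, 1977.

\bibitem[Mat86]{Mat} H.~Matsumura. \emph{Commutative Ring Theory}. Cambridge
University Press, 1986.

\bibitem[Nis91]{N91} N.~Nisan. Lower bounds for non-commutative computation.
\emph{Proc. STOC}, 1991.

\bibitem[Reu80]{Reu80} C.~Reutenauer. S\'eries formelles et alg\`ebres
syntactiques. \emph{J. Algebra} 66 (1980), 448--483.

\bibitem[Rev73]{Rev73} P.~Revoy. Alg\`ebres de Weyl en caract\'eristique $p$.
\emph{C. R. Acad. Sci. Paris S\'er. A} 276 (1973), 225--228.

\bibitem[Sch80]{Sch80} J.~T. Schwartz. Fast probabilistic algorithms for
verification of polynomial identities. \emph{J. ACM} 27 (1980), 701--717.

\bibitem[Zip79]{Zip79} R.~Zippel. Probabilistic algorithms for sparse
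polynomials. \emph{Proc. EUROSAM}, 1979.

\end{thebibliography}

\end{document}
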